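\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.2in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\operatorname{la}}

\title[Linear arboricity of dense graphs]{Proof of the linear arboricity conjecture for graphs of linear maximum degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that, for fixed $\alpha>0$ and large $n$, every graph on $n$ vertices with maximum degree $\Delta\ge\alpha n$ can be decomposed into $\lceil(\Delta+1)/2\rceil$ linear forests. This number is optimal for every regular graph, and the result settles the dense case of a conjecture made by Akiyama, Exoo and Harary in 1980. The argument is based on the partition of a dense regular graph into robust expanders due to K\"uhn, Lo, Osthus and Staden.
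\end{abstract}

\maketitle

\section{Introduction}

We prove the linear arboricity conjecture for all large graphs whose maximum degree is at least a fixed proportion of their order. A \emph{linear forest} is a vertex-disjoint union of paths, and the \emph{linear arboricity} $\la(G)$ is the least number of linear forests into which the edges of $G$ can be partitioned. In 1980 Akiyama, Exoo and Harary~\cite{AEH3} conjectured the following analogue of Vizing's theorem: \emph{every graph $G$ of maximum degree $\Delta$ satisfies $\la(G)\le\lceil(\Delta+1)/2\rceil$.}

The conjecture is known for $\Delta\le6$ and for $\Delta\in\{8,10\}$~\cite{AEH3,AEH4,EP,Guldan}. Alon~\cite{Alon} showed that $\la(G)\le(1/2+o(1))\Delta$. After further work by several authors, including Ferber, Fox and Jain~\cite{FFJ}, the error term was reduced to $O(\sqrt\Delta\log^4\Delta)$ by Lang and Postle~\cite{LP}. For graphs on $n$ vertices, Christoph, Dragani\'c, Gir\~ao, Hurley, Michel and M\"uyesser~\cite{CDGHMM} proved that $\la(G)\le\Delta/2+O(\log n)$. To our knowledge, this was the best general bound when $\Delta$ is linear in $n$.

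The exact bound holds for random regular graphs, by McDiarmid and Reed~\cite{MR}, and for binomial random graphs, where the final range was treated by Dragani\'c and Krivelevich~\cite{DK}. Glock, K\"uhn and Osthus~\cite{GKO} verified it for dense quasirandom graphs and for large regular graphs of degree at least $\lfloor(n-1)/2\rfloor$. Gao and Shan~\cite{GS} verified it for large robust expanders of linear minimum degree, and in particular when the minimum degree is at least $(1+\eps)n/2$. Our result needs no assumption on minimum degree or expansion, and it applies at every positive density.

\begin{theorem}\label{main}
For every $\alpha>0$ there is an $n_0$ such that every graph $G$ on $n\ge n_0$ vertices with maximum degree $\Delta\ge\alpha n$ satisfies $\la(G)\le\lceil(\Delta+1)/2\rceil$.
\end{theorem}

The starting point is the method by which K\"uhn, Lo, Osthus and Staden~\cite{KLOS1,KLOS2} solved the Hamilton cycle problem of Bollob\'as and H\"aggkvist. They split a dense regular graph into robust expanders, find a system of paths which both balances and connects these pieces, and extend it inside each piece. Gruslys and Letzter~\cite{GL} used a partition of this kind to show that a dense $D$-regular graph has a spanning linear forest with at most $n/(D+1)$ paths. For odd $D$, Theorem~\ref{main} decomposes the whole graph into linear forests with this many paths on average. So we need linearly many path systems, which together use every edge between the pieces. Inside the pieces we apply decomposition theorems of K\"uhn and Osthus~\cite{KO}, Granet~\cite{Granet}, and Chen, Folz and Shan~\cite{CFS}. These tools require linear degree, and we make no claim about the conjecture for sparser graphs.

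Section~\ref{examples} explains why the bound is tight and Section~\ref{sketch} outlines the argument. Definitions and quoted results are collected in Section~\ref{tools}. The edges between the pieces are decomposed in Section~\ref{outside} and the edges inside them in Section~\ref{inside}. The two parts are combined in Section~\ref{final}.

\section{The extremal examples}\label{examples}

The following well-known observation shows that every regular graph covered by Theorem~\ref{main} is extremal.

\begin{proposition}\label{tight}
Let $G$ be a $D$-regular graph on $n$ vertices, where $D\ge1$. Then $\la(G)\ge\lceil(D+1)/2\rceil$. If $D=2k-1$, then in every decomposition of $G$ into $k$ spanning linear forests each vertex is an end of exactly one path.
\end{proposition}

\begin{proof}
A linear forest has fewer than $n$ edges, so $\la(G)>D/2$. If $D=2k-1$, then each vertex has degree one in one of the $k$ forests and degree two in all the others.
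\end{proof}

So when $D=2k-1$ there are only $n/2$ paths in total. Two examples show how restrictive this is. If $G$ is a disjoint union of copies of $K_{D+1}$, then each forest must contain a Hamilton path of each copy. Next, suppose that $V(G)$ has a partition $A,B$ in which $B$ is independent and $|A|=|B|+t$ for some $t>0$. A forest with no edge inside $A$ has at least $t$ paths, so there are at most $n/(2t)$ such forests. Thus, if $t$ is large but $t=o(n)$, the $o(n^2)$ edges inside $A$ must be spread over almost all the forests. In particular, we cannot dispose of the atypical edges of $G$ using only a few forests.

\section{Sketch of the proof}\label{sketch}

\subsection{Robust partitions and path systems}

We may assume that $G$ is $(2k-1)$-regular, and we think of the $k$ forests as colours. After a small set $U$ of vertices has been set aside, the robust partition consists of boundedly many \emph{cores}. These are almost regular and very well connected, and some may be bipartite. We first colour the edges outside the cores. Each colour class must be a linear forest and must satisfy a parity or balance condition in every core. We also require each colour to have a path end in every core. This end will later allow us to avoid cycles.

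By Proposition~\ref{tight}, a core with $N$ vertices has exactly $N$ ends to distribute. We orient the paths. If a colour enters a core as often as it leaves, then it needs two ends there, so cores with $N<2k$ cause a problem. However, regularity forces such a core to be joined to the rest of the graph by many edges. We use these edges to make sufficiently many colours enter and leave unequally often. A single end then suffices for each such colour.

\subsection{Completing the path systems inside a core}

The known Hamilton decomposition theorems do not allow us to prescribe different conditions for different cycles. We therefore divide the colours into boundedly many \emph{blocks}, and arrange that all the conditions for the $j$th block concern only a small set $S_j$ of core vertices. (A similar localisation is used for exceptional edges in~\cite{CKLOT}.) We enlarge $S_j$ to a random-like set $T_j$, and complete the colours of the block one at a time inside $T_j$. Each colour is left with a single gap, and this gap lies between the same two vertices $x_j,x_j'$ for the whole block.

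All colours of the block now need the same thing, namely an $x_jx_j'$-path through the vertices of the core outside $T_j$. We split the unused edges among the blocks, identify $x_j$ with $x_j'$, and take a Hamilton decomposition of a suitable orientation. (Auxiliary vertices are also used to turn Hamilton decompositions into path decompositions in~\cite{GKO}.)

\section{Notation, definitions and general tools}\label{tools}

\subsection{General notation}

Graphs are simple unless stated otherwise, and digraphs may contain two opposite arcs. We write $[k]:=\{1,\dots,k\}$, and $a=b\pm c$ means $|a-b|\le c$. The notation $a\ll b$ means that $a$ is positive and is at most a suitable non-decreasing function of $b$. For vertex sets $A,B$, which may overlap, $e_H(A,B)$ is the number of pairs $(a,b)\in A\times B$ such that $ab$ is an edge of $H$ (or an arc from $a$ to $b$). We put $d_H(A):=\sum_{v\in A}d_H(v)$, and define $d^+_H(A)$ and $d^-_H(A)$ similarly. If $M$ is a set of pairs of vertices, then $H+M$ is the multigraph obtained by adding these pairs as new edges. Two parallel edges count as a cycle.

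A graph or digraph $H$ has \emph{sides} $X,Y$ if either $X=Y=V(H)$, or $X,Y$ is a bipartition of $H$ into non-empty sets. We call $H$ \emph{plain} in the first case and \emph{bipartite} in the second. The sides $X$ and $Y$ are \emph{opposite} to each other. A function $f:V(H)\to\mathbb Z$ is \emph{balanced} if $\sum_v f(v)$ is even in the plain case, and if $\sum_{v\in X}f(v)=\sum_{v\in Y}f(v)$ in the bipartite case.

\subsection{Robust partitions and robust expanders}

Let $G$ be a $D$-regular graph on $n$ vertices with $D\ge\alpha n$. A \emph{robust partition of $G$ with parameters $\rho,\nu,\tau$} is a family of vertex-disjoint subgraphs, called \emph{components}, which cover $V(G)$ and satisfy the conditions below. Each component is either a plain graph $G[X]$ or a bipartite graph $G[X,Y]$.
\begin{itemize}
\item[(R1)] There are at most $2/\alpha$ distinct sides in total, and opposite sides differ in size by at most $\rho n$.
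\item[(R2)] Every component has minimum degree at least $\alpha^2n/4$.
\item[(R3)] At most $2\rho n^2/\alpha$ edges lie in no component.
\item[(R4)] The sides of each component can be named $X,Y$ so that, for all $S\subseteq X$ with $\tau|X|\le|S|\le(1-\tau)|X|$, at least $|S|+\nu|X|$ vertices of $Y$ have at least $\nu|X|$ neighbours in $S$.
\end{itemize}
These conditions are consequences of (D1)--(D6) in~\cite[Section~4.2]{KLOS2}. So the structure theorem of K\"uhn, Lo, Osthus and Staden gives the following.

\begin{theorem}[{\cite[Theorem~3.1]{KLOS1}}]\label{structure}
Given $\alpha,\tau>0$ and a non-decreasing function $g:(0,1)\to(0,1)$, there is an $n_0$ with the following property. Every $D$-regular graph on $n\ge n_0$ vertices with $D\ge\alpha n$ has a robust partition with parameters $\rho,\nu,\tau$, for some $\rho\le\nu\le\tau$ with $\rho\le g(\nu)$ and $1/n_0\le g(\rho)$.
\end{theorem}

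A digraph whose sides both have size $M$ is a \emph{robust $(\nu,\tau)$-outexpander} if, for every subset $S$ of a side with $\tau M\le|S|\le(1-\tau)M$, at least $|S|+\nu M$ vertices have at least $\nu M$ inneighbours in $S$. A graph is a \emph{robust $(\nu,\tau)$-expander} if this holds when each edge is replaced by two opposite arcs. (Normalising by the number of vertices instead of $M$ changes $\nu$ by a factor of at most two, which does not affect the next two statements.) The first result is the simplest case of the Hamilton-linkedness results in~\cite{KLOS1}.

\begin{theorem}[\cite{KLOS1}]\label{linked}
Let $1/M\ll\nu\ll\tau\ll\beta$. Let $H$ be a plain or bipartite robust $(\nu,\tau)$-expander with sides $X,Y$ of size $M$ and with $\delta(H)\ge\beta M$. Then any distinct $x\in X$ and $y\in Y$ are the ends of a Hamilton path of $H$.
\end{theorem}

The second is due to K\"uhn and Osthus in the plain case and to Granet in the bipartite case.

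\begin{theorem}[\cite{KO,Granet}]\label{hamdec}
For every $\beta>0$ there is a $\tau>0$ such that the following holds for every $\nu>0$ and all sufficiently large $M$. Every $r$-regular plain or bipartite robust $(\nu,\tau)$-outexpander with sides of size $M$ and with $r\ge\beta M$ has a decomposition into directed Hamilton cycles.
\end{theorem}

We will verify expansion by counting edges across cuts.

\begin{proposition}\label{cuts}
Let $\nu,\theta\ll\mu,\tau$. Let $R$ be a digraph with sides of size $M$ whose in- and outdegrees all lie in an interval $[r,r+\theta M]$, where $r\ge0$. Suppose that, for both orderings $X,Y$ of the sides and all $S\subseteq X$ and $T\subseteq Y$,
\[
e_R(S,Y\setminus T)+e_R(X\setminus S,T)\ge\mu|S||Y\setminus T|-\theta M^2.
\]
Then $R$ is a robust $(\nu,\tau)$-outexpander.
\end{proposition}

\begin{proof}
Let $S\subseteq X$ with $\tau M\le|S|\le(1-\tau)M$, and let $T$ be the set of vertices with at least $\nu M$ inneighbours in $S$. Suppose that $|T|<|S|+\nu M$. We have $e_R(S,Y\setminus T)\le\nu M^2$ and
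\[
e_R(X\setminus S,T)=d^-_R(T)-d^+_R(S)+e_R(S,Y\setminus T)\le(2\nu+\theta)M^2.
\]
So $3\nu+2\theta\ge\mu\tau(\tau-\nu)$, a contradiction.
\end{proof}

\subsection{Cores}

Following Chen, Folz and Shan~\cite{CFS}, we describe our pieces in terms of walks. Throughout, $L\ge3$ is an odd integer. A graph on $N$ vertices with sides $X,Y$ is a \emph{$(\beta,L)$-core} if, for all $x\in X$ and $y\in Y$ (possibly equal), it contains at least $\beta N^{L-1}$ walks of length $L$ from $x$ to $y$.

\begin{proposition}\label{core}
Let $H$ be a $(\beta,L)$-core on $N$ vertices with sides $X,Y$.
\begin{itemize}
\item[(i)] $H$ has minimum degree at least $\beta N$ and diameter at most $L+1$.
\item[(ii)] Mark at most $\theta N$ vertices and a set of edges of maximum degree at most $\theta N$. For any $x,y$, at most $2L\theta N^{L-1}$ walks of length $L$ from $x$ to $y$ have a marked edge or a marked inner vertex. In particular, if $\theta\le\beta/(4L)$, then deleting everything marked leaves a $(\beta/2,L)$-core.
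\item[(iii)] For all $S\subseteq X$ and $T\subseteq Y$ we have $e_H(S,Y\setminus T)+e_H(X\setminus S,T)\ge(\beta/L)|S||Y\setminus T|$.
\end{itemize}
\end{proposition}

\begin{proof}
There are at most $d_H(x)N^{L-2}$ walks of length $L$ from $x$ to $y$, and (i) follows. For (ii), fix the position of a marked edge or marked inner vertex. Then some inner vertex has at most $\theta N$ choices once the others are given.

For (iii), a walk of length $L$ from $S$ to $Y\setminus T$ cannot alternate between $S$ and $T$ throughout. So it has a step from $S$ to $Y\setminus T$ or from $T$ to $X\setminus S$. There are at least $\beta N^{L-1}|S||Y\setminus T|$ such walks, and a given step occurs in at most $LN^{L-1}$ of them.
\end{proof}

\begin{corollary}\label{hampath}
Let $1/N\ll\theta\ll\beta,1/L$. Let $H$ be a $(\beta,L)$-core on $N$ vertices with sides $X,Y$, where $|X|=|Y|$ and $\Delta(H)-\delta(H)\le\theta N$. Then any distinct $x\in X$ and $y\in Y$ are the ends of a Hamilton path of $H$.
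\end{corollary}

\begin{proof}
Choose $\theta\ll\nu\ll\tau\ll\beta,1/L$. By Propositions~\ref{core}(iii) and~\ref{cuts}, $H$ is a robust $(\nu,\tau)$-expander. Now apply Proposition~\ref{core}(i) and Theorem~\ref{linked}.
\end{proof}

We also use the prescribed palette theorem of Chen, Folz and Shan. (In the bipartite case they normalise by the size of the larger side, which lies between $N/2$ and $N$.)

\begin{theorem}[{\cite[Theorem~2.3]{CFS}}]\label{palette}
Let $1/N,\theta\ll\beta,1/L$ and let $H$ be a $(\beta,L)$-core on $N$ vertices. Let $\Sigma$ be a finite set. For each $\sigma\in\Sigma$, let $V_\sigma\subseteq V(H)$ be a set of size at least $(1-\theta)N$ whose indicator function is balanced. Suppose that every vertex $v$ lies in exactly $d_H(v)$ of these sets, and that $\delta(H)\ge|\Sigma|-\theta N$. Then $H$ has a decomposition into matchings, one for each $\sigma\in\Sigma$, such that the matching for $\sigma$ has vertex set $V_\sigma$.
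\end{theorem}

Finally, we extract cores from a robust partition.

\begin{lemma}\label{getcores}
Let $1/n\ll\rho\ll\eps\ll\nu,\alpha$ and $\nu\le\tau:=\alpha^2/8$. Put
\begin{equation}\label{betaL}
L:=2\lceil4/(\alpha\nu)\rceil+3\quad\text{and}\quad\beta:=(\alpha^2\nu/20)^{L-1}/2.
\end{equation}
Let $G$ be a $D$-regular graph on $n$ vertices with $D\ge\alpha n$ which has a robust partition with parameters $\rho,\nu,\tau$. Let $U$ be the set of vertices incident with at least $\eps n$ edges lying in no component. Then $|U|\le\sqrt\rho n$. Moreover, for every component $C$, the graph $C-U$ is a $(\beta,L)$-core whose sides have size at least $D-2\sqrt\rho n$ and differ in size by at most $2\sqrt\rho n$.
\end{lemma}

\begin{proof}
The bound on $|U|$ follows from (R3). Every side of a component has size at least $\alpha^2n/4$ by (R2), so by (R3) it contains a vertex of degree at least $D-\sqrt\rho n$ in that component. Together with (R1), this gives the assertions about the sides.

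Let $C$ be a component with sides $X,Y$ as in (R4), and put $\nu':=\alpha^2\nu/20$. For a subset $S$ of a side, let $\Phi(S)$ be the set of vertices with at least $\nu'n$ neighbours in $S$ in the graph $C$. By (R3),
\[
D|S|-4\rho n^2/\alpha\le d_C(S)\le D|\Phi(S)|+\nu'n^2,
\]
so $|\Phi(S)|\ge|S|-\alpha\nu n/10$. Since $|X|\ge\alpha n/2$, (R4) now gives $|\Phi^2(S)|\ge|S|+\alpha\nu n/4$ for all $S\subseteq X$ with $\tau|X|\le|S|\le(1-\tau)|X|$. If instead $|S|>(1-\tau)|X|$, then $\Phi(S)=Y$ and $\Phi^2(S)=X$ by (R2).

Every $y\in Y$ has $|N_C(y)|\ge\tau|X|$, so $\Phi^{L-1}(N_C(y))=X$. Hence $y$ is joined to each $x\in X$ by at least $(\nu'n)^{L-1}$ walks of length $L$. At most $L|U|n^{L-2}\le\beta n^{L-1}$ of these have an inner vertex in $U$.
\end{proof}

\section{The edges outside the cores}\label{outside}

Throughout this section, $G$ and $U$ are as in Lemma~\ref{getcores}, the degree $D=2k-1$ is odd, and
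\begin{equation}\label{hier}
1/n\ll\rho\ll\eps\ll\gamma\ll1/p\ll\beta,1/L,\alpha,
\end{equation}
where $p$ is an integer. The \emph{cores} are the graphs $C-U$, and a \emph{side} now means a side of a core. So the sides partition the set $V(G)\setminus U$ of \emph{core vertices}. Let $F$ be the spanning subgraph of $G$ formed by the edges lying in no core. Every core vertex has degree at most $2\eps n$ in $F$.

Put $m:=p^2$. Partition $[k]$ into \emph{blocks} $K_1,\dots,K_m$ whose sizes $q_j:=|K_j|$ differ by at most one. Our goal here is the next lemma, in which $f_c(v)$ is the number of core edges that colour $c$ will receive at $v$.

\begin{lemma}\label{skeleton}
There are a decomposition of $F$ into spanning linear forests $Q_1,\dots,Q_k$, functions $f_1,\dots,f_k:V(G)\setminus U\to\{0,1,2\}$ and sets $S_1,\dots,S_m$ of core vertices such that the following hold.
\begin{itemize}
\item[(Q1)] Each $S_j$ has size at most $4n/p$, and each vertex lies in at most $2p$ of these sets. If $c\in K_j$, then $f_c=2$ outside $S_j$.
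\item[(Q2)] Every core vertex $v$ satisfies $\sum_cf_c(v)=D-d_F(v)$, and $d_{Q_c}(v)+f_c(v)\le2$ for all $c$.
\item[(Q3)] Each $f_c$ is balanced on each core.
\item[(Q4)] For every $c$, each core contains a vertex $v$ with $d_{Q_c}(v)=0$ and $f_c(v)=1$.
\end{itemize}
\end{lemma}

We first distribute the edges of $F$ among the blocks, and then do the same with the path ends. K\"onig's edge-colouring theorem will split each block into individual colours.

\subsection{Distributing the edges among the blocks}

\begin{lemma}\label{blocks}
There are an orientation of $F$, a decomposition of it into acyclic digraphs $F_1,\dots,F_m$, and sets $A_1,\dots,A_m$ of core vertices such that the following hold.
\begin{itemize}
\item[(i)] Each $A_j$ has size at most $3n/p$ and contains every core vertex incident with an arc of $F_j$. Each vertex lies in at most $2p-1$ of these sets.
\item[(ii)] For $x\in U$ and $j\in[m]$ we have $d^+_{F_j}(x)=d^-_{F_j}(x)=q_j$, except that $d^-_{F_1}(x)=q_1-1$.
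\item[(iii)] For every side $Z$ and every $j$, both $d^+_{F_j}(Z)$ and $d^-_{F_j}(Z)$ equal $d_F(Z)/(2m)\pm\sqrt\gamma n$.
\item[(iv)] If $Z$ is the vertex set of a plain core, then $\sum_j|d^+_{F_j}(Z)-d^-_{F_j}(Z)|\ge2k-|Z|$.
\end{itemize}
\end{lemma}

\begin{proof}
We begin by partitioning $E(F)$ into classes. For $x\in U$ and a side $Z$, the set of edges from $x$ to $Z$ is called a \emph{star} if it has size at least $\eps^2n$. By (R2), each $x\in U$ has at least $\alpha^2n/5$ neighbours in some side belonging to its own component. Fix such a side $h(x)$, and call the corresponding star the \emph{home star} of $x$. Put $U_Z:=\{x\in U:h(x)=Z\}$. The sets $Z$ and $U_Z$, over all sides $Z$, partition $V(G)$ into at most $4/\alpha$ \emph{cells}.

The edges of $F$ lying in no star form a graph of maximum degree at most $2\eps n$, in which the vertices of $U$ have degree at most $|U|+2\eps^2n/\alpha\le\eps n$. Partition these edges into at most $16/\alpha^2$ \emph{bundles} according to the cells containing their ends. A bundle is \emph{large} if it has at least $\gamma n$ edges, and \emph{small} otherwise. A \emph{class} is a star or a bundle. Give every edge a reference direction, so that within each class all tails lie in one cell and all heads lie in one cell.

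Identify $[m]$ with $[p]^2$. Give each core vertex a uniformly random label in $[p]^2$, and let $A_j$ consist of those whose label agrees with $j$ in at least one coordinate. For every $v\in V(G)$ and $j\in[m]$ choose $r_j(v)$ uniformly from $(-1,1)$. All these choices are independent. Define a linear order $<_j$ on $V(G)$ as follows. First come the core vertices with $r_j<0$, then the vertices of $U$, and then the remaining core vertices. Each of the three groups is ordered by $r_j$.

An \emph{option} is an element of $[m]\times\{+,-\}$. The \emph{list} of an edge $e$ has one option for each $j$ such that $A_j$ contains all ends of $e$ outside $U$. This option is $(j,+)$ if the reference direction of $e$ increases in $<_j$, and $(j,-)$ otherwise. Every list is non-empty, because vertices with labels $(a,b)$ and $(a',b')$ both lie in $A_{(a,b')}$. We will select an option $(j,\pm)$ from the list of each edge, put the edge into $F_j$, and orient it increasingly in $<_j$. Any such selection makes all the $F_j$ acyclic.

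Call a class $\Gamma$ \emph{flexible} if the following holds. Whenever integers $a_o$, indexed by the options, sum to $|\Gamma|$ and satisfy
\begin{equation}\label{flex}
a_o=\frac{|\Gamma|}{2m}\pm\frac{|\Gamma|}{16m^4},
\end{equation}
we can select options for the edges of $\Gamma$ so that each $o$ is selected exactly $a_o$ times.

\medskip\noindent\textbf{Claim.} \emph{With positive probability, all stars and all large bundles are flexible and $|A_j|\le3n/p$ for all $j$.}

\medskip
Fix an edge, let $\mathcal L$ be its list, and let $O$ be a non-empty proper set of options. By symmetry, a uniformly random member of the random list $\mathcal L$ is uniformly distributed over all $2m$ options. There are options $o\in O$ and $o'\notin O$ belonging to different blocks, say $(a,b)$ and $(a',b')$. With probability at least $1/m^2$, all ends of the edge outside $U$ have label $(a,b')$. So $\mathcal L$ contains both $o$ and $o'$ with probability at least $1/(4m^2)$. As $|\mathcal L|\le m$, it follows that
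\[
\frac{|O|}{2m}\ge\mathbb P(\mathcal L\subseteq O)+\kappa,\qquad\text{where }\kappa:=\frac1{4m^3}.
\]
Let $N(\Gamma,O)$ be the number of edges of $\Gamma$ whose list is contained in $O$. Suppose that $N(\Gamma,O)$ exceeds its mean by at most $\kappa|\Gamma|/2$ for all such $O$. Then~\eqref{flex} implies that $N(\Gamma,O)\le\sum_{o\in O}a_o$, so $\Gamma$ is flexible by Hall's theorem.

The lists of the edges of a star are independent. So by Chernoff's bound, all stars are flexible with probability $1-o(1)$. The bounds on the $|A_j|$ also hold with probability $1-o(1)$. In a large bundle $\Gamma$, disjoint edges have independent lists, so $N(\Gamma,O)$ has variance at most $4\eps n|\Gamma|$. By Chebyshev's inequality, it exceeds its mean by more than $\kappa|\Gamma|/2$ with probability at most $16\eps/(\kappa^2\gamma)$. There are at most $4^m\cdot16/\alpha^2$ such pairs $(\Gamma,O)$, so the claim follows from~\eqref{hier}.

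\medskip
Fix an outcome as in the claim. Then (i) will hold. Select options arbitrarily for the edges of the small bundles. For every other class $\Gamma$ which is not a home star, choose provisional integers $a_o(\Gamma)=|\Gamma|/(2m)\pm1$ with sum $|\Gamma|$. The home stars will be used at the end to ensure (ii).

We now adjust these integers to obtain (iv). Let $Z$ be the vertex set of a plain core with $|Z|<2k$. The corresponding component has vertex set $Z\cup U_Z$. We assert that some star or large bundle $\Gamma_Z$ consists of edges between $Z\cup U_Z$ and its complement. If there is an $x\in U_Z$, then $x$ has at least $\eps n-|U|$ neighbours in sides other than $Z$, and this yields a suitable star. If $U_Z=\emptyset$, then every vertex of $Z$ has a neighbour outside $Z$, since $|Z|\le D$. So at least $\alpha n/2$ edges leave $Z$, and they cannot all lie in small bundles. This proves the assertion. Note that no home star joins two components.

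Choose distinct blocks $j_Z$ for all such $Z$, and put $\lambda:=\lceil3\sqrt\rho n\rceil\ge2k-|Z|$. Provided that (ii) holds, $d^+_{F_j}(Z)-d^-_{F_j}(Z)$ is the number of arcs of $F_j$ leaving $Z\cup U_Z$ minus the number entering it, with a further $|U_Z|$ subtracted if $j=1$. So it is determined by the choices made so far. Transferring $\lambda$ from $a_{(j_Z,+)}(\Gamma_Z)$ to $a_{(j_Z,-)}(\Gamma_Z)$ changes this difference by $2\lambda$ for $j=j_Z$, and affects no other block. By making the transfer if necessary, we ensure that the difference for $j=j_Z$ has absolute value at least $\lambda$. This gives (iv).

The classes concerned have at least $\eps^2n$ edges, so the adjusted integers still satisfy~\eqref{flex}. Select options for their edges accordingly. Now consider the home star $\Gamma$ of a vertex $x$. Condition (ii) prescribes how often each option must be selected on $\Gamma$. These $2m$ numbers sum to $|\Gamma|$, because $d_F(x)=2k-1$. Any two of them differ by at most
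\[
\eps n+2(2/\alpha+\lambda)+2\le2\eps n,
\]
where the three terms come from the bundles, the other stars at $x$, and the prescribed degrees. Since $|\Gamma|\ge\alpha^2n/5$, these numbers satisfy~\eqref{flex}. So we can achieve (ii).

It remains to check (iii). Let $F'$ and $F'_j$ be obtained from $F$ and $F_j$ by deleting the home stars. For a fixed option, consider the difference between the number of times it is selected on $\Gamma$ and $|\Gamma|/(2m)$. The absolute values of these differences, over all classes $\Gamma\subseteq E(F')$, sum to at most $16\gamma n/\alpha^2+2|U|/\alpha+\lambda\le17\gamma n/\alpha^2$. Hence
\begin{align*}
d^+_{F_j}(Z)&=d^+_{F'_j}(Z)+d^-_{F_j}(U_Z)-d^-_{F'_j}(U_Z)\\
&=\frac{d_{F'}(Z)+D|U_Z|-d_{F'}(U_Z)}{2m}\pm\Big(\frac{68\gamma n}{\alpha^2}+2|U|\Big)=\frac{d_F(Z)}{2m}\pm\sqrt\gamma n.
\end{align*}
The calculation for $d^-_{F_j}(Z)$ is symmetric.
\end{proof}

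\subsection{Distributing the path ends}

Fix $F_j$ and $A_j$ as in Lemma~\ref{blocks}. Add a new vertex $z$ adjacent to all of $V(G)$. The edge $zv$ will record the colour in which $v$ is the end of a path.

\begin{lemma}\label{ends}
The edges at $z$ can be oriented and distributed among the $F_j$ so that the resulting digraphs $F_j^*$ satisfy the following for every $j$.
\begin{itemize}
\item[(i)] Every vertex of $U$ has in- and outdegree $q_j$ in $F_j^*$.
\item[(ii)] If $Z,Z'$ are opposite sides, then $q_j|Z|-d^+_{F_j^*}(Z)=q_j|Z'|-d^-_{F_j^*}(Z')$.
\item[(iii)] In $F_j^*$, each core contains at least $q_j$ outneighbours of $z$ or at least $q_j$ inneighbours of $z$.
\item[(iv)] The set $E_j$ of core vertices adjacent to $z$ in $F_j^*$ is disjoint from $A_j$ and has size at most $n/p$.
\end{itemize}
\end{lemma}

\begin{proof}
Orient the edges from $z$ to $U$ away from $z$ and put them into $F_1^*$. This gives (i). For each side $Z$ we next choose the numbers $s_j(Z)$ and $t_j(Z)$ of out- and inneighbours that $z$ will have in $Z$ in the digraph $F_j^*$. They must satisfy $\sum_j(s_j(Z)+t_j(Z))=|Z|$.

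\medskip\noindent\textbf{Case 1.} \emph{The core is plain, with vertex set $Z$.}

\smallskip
Put $e_j:=d^+_{F_j}(Z)-d^-_{F_j}(Z)$, so that $|e_j|\le2\sqrt\gamma n\le q_j$. Condition (ii) says that $s_j(Z)-t_j(Z)=e_j$. Start with the solution in which the larger of the two numbers is $q_j$. The total is then $2k-\sum_j|e_j|$, which is at most $|Z|$ by Lemma~\ref{blocks}(iv). Modulo $2$ we have $\sum_j|e_j|\equiv d_F(Z)\equiv D|Z|\equiv|Z|$. So we can reach the total $|Z|$ by increasing $s_j(Z)$ and $t_j(Z)$ by one simultaneously, running through the blocks cyclically.

\medskip\noindent\textbf{Case 2.} \emph{The core is bipartite, with sides $X,Y$.}

\smallskip
Here (ii) says that $s_j(Y)=t_j(X)-e_j$ and $t_j(Y)=s_j(X)-e'_j$, where
\begin{align*}
e_j&:=q_j(|X|-|Y|)-d^+_{F_j}(X)+d^-_{F_j}(Y),\\
e'_j&:=q_j(|X|-|Y|)-d^-_{F_j}(X)+d^+_{F_j}(Y).
\end{align*}
Since $G$ is regular, $d_F(X)-d_F(Y)=D(|X|-|Y|)$. It follows that $\sum_j(e_j+e'_j)=|X|-|Y|$. By Lemmas~\ref{getcores} and~\ref{blocks}(iii), it also follows that $|e_j|,|e'_j|\le3\sqrt\gamma n\le q_j/2$. Start with $s_j(X):=q_j$ and $t_j(X):=\lceil q_j/2\rceil$. The total is at most $3k/2+m\le|X|$. Increase the $t_j(X)$ cyclically until it equals $|X|$. The two equations now define non-negative numbers $s_j(Y),t_j(Y)$ with total $|Y|$.

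\medskip
In both cases (ii) and (iii) will hold, and $s_j(Z)+t_j(Z)\le3n/m$ for every side $Z$. We have created $|Z|$ places for the vertices of $Z$. Forbid a vertex of $A_j$ to take a place in block $j$. Each place is forbidden to at most $3n/p$ vertices, and each vertex is forbidden at most $2p\cdot3n/m=6n/p$ places. Both numbers are less than $|Z|/2$, so Hall's theorem gives a permitted bijection between vertices and places. Finally, $|E_j|\le(2/\alpha)(3n/m)\le n/p$.
\end{proof}

\subsection{Proof of Lemma~\ref{skeleton}}

Put $S_j:=A_j\cup E_j$, and consider a fixed $j$. Core vertices have degree at most $2\eps n+1\le q_j$ in $F_j^*$. So by Lemma~\ref{ends}(ii) we can add \emph{dummy} arcs, each going from a side to the opposite side, until every core vertex has in- and outdegree $q_j$. Here loops and parallel arcs are allowed. Now every vertex other than $z$ has in- and outdegree $q_j$, so the in- and outdegree of $z$ are equal. Add dummy loops at $z$ to make them divisible by $q_j$.

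Form a bipartite multigraph with an edge $u^+v^-$ for every arc from $u$ to $v$. Split each of $z^+$ and $z^-$ into vertices of degree $q_j$. By Lemma~\ref{ends}(iii) we can do this so that, for every core, all the edges at one of these new vertices correspond to arcs between $z$ and that core. The resulting multigraph is $q_j$-regular, so by K\"onig's theorem it decomposes into $q_j$ perfect matchings. Index these by $K_j$, and colour the arcs accordingly.

For $c\in K_j$, let $Q_c$ be the underlying graph of the arcs of $F_j$ with colour $c$. Each vertex of $G$ has exactly one incoming and one outgoing arc of colour $c$, and $F_j$ is acyclic. So $Q_c$ is a linear forest. For a core vertex $v$, let $f_c(v)$ be its degree in the dummy arcs of colour $c$, where loops count twice. Then (Q1) and (Q3) are immediate.

The sum $d_{Q_c}(v)+f_c(v)$ equals $1$ if $zv$ has colour $c$, and equals $2$ otherwise. Summing over all $c\in[k]$ gives (Q2). Finally, our splitting of $z$ ensures that every core contains a vertex $v$ such that $zv$ has colour $c$. Since $E_j\cap A_j=\emptyset$, this vertex is isolated in $Q_c$. This proves (Q4). \qed

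\section{The edges inside a core}\label{inside}

This section deals with a single core and is independent of Section~\ref{outside}. In the application, the pairs in $M_c$ below will represent paths which already have colour $c$.

\begin{lemma}\label{complete}
Let $1/N\ll1/m\le\zeta\ll\beta,1/L$, and let $H$ be a $(\beta,L)$-core on $N$ vertices. Let $K_1,\dots,K_m$ be a partition of $[k]$ into sets whose sizes differ by at most one. Let $S_1,\dots,S_m\subseteq V(H)$ have size at most $\zeta N$, with each vertex in at most $\zeta m$ of them. For each $c\in[k]$, let $f_c:V(H)\to\{0,1,2\}$ be balanced, and let $M_c$ be a set of disjoint pairs of vertices from $f_c^{-1}(1)$. Suppose that
\begin{itemize}
\item[(a)] $\sum_cf_c(v)=d_H(v)$ for every vertex $v$;
\item[(b)] $f_c=2$ outside $S_j$ whenever $c\in K_j$;
\item[(c)] for every $c$, some vertex $w_c\in f_c^{-1}(1)$ lies in no pair of $M_c$.
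\end{itemize}
Then $H$ has a decomposition into spanning subgraphs $P_1,\dots,P_k$ such that, for every $c$, we have $d_{P_c}=f_c$ and $P_c+M_c$ is a forest.
\end{lemma}

For the rest of the section we assume these hypotheses. Write $V:=V(H)$ and $q_j:=|K_j|$, and let $X,Y$ be the sides of $H$. Choose $\eta$ with $\zeta\ll\eta\ll\beta,1/L$. By (a) we have $2k\ge\delta(H)\ge\beta N$, and then (b) gives $2k(1-2\zeta)\le\delta(H)\le N$. Hence
\begin{equation}\label{degrees}
\frac{\beta N}{3m}\le q_j\le\frac Nm\quad\text{and}\quad 2k-2\zeta N\le d_H(v)\le2k
\end{equation}
for all $j$ and $v$.

\subsection{Giving the colours of a block the same requirements}

\begin{lemma}\label{equalise}
For each $j\in[m]$ there are a set $T_j$ with $S_j\subseteq T_j\subseteq V$, distinct vertices $x_j,x_j'\in(X\cap T_j)\setminus S_j$, a set $W_j\subseteq Y\setminus T_j$ of $q_j$ common neighbours of $x_j$ and $x_j'$, and spanning subgraphs $P_c'$ of $H[T_j]$ for $c\in K_j$, such that the following hold.
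\begin{itemize}
\item[(T1)] $|T_j|\le2\eta N$, and each vertex lies in at most $2\sqrt\eta m$ of the sets $T_j$.
\item[(T2)] If $H$ is plain, then $|V\setminus T_j|$ is odd. If $H$ is bipartite, then $|Y\setminus T_j|=|X\setminus T_j|+1$.
\item[(T3)] For $c\in K_j$, every $v\in T_j$ has degree $f_c(v)$ in $P_c'+\{x_jx_j'\}$, and $P_c'+\{x_jx_j'\}+M_c$ is a forest.
\item[(T4)] The graphs $P_c'$ for $c\in[k]$ and $H[\{x_j,x_j'\},W_j]$ for $j\in[m]$ are pairwise edge-disjoint.
\end{itemize}
\end{lemma}

\begin{proof}
We treat the blocks in order. At the start of block $j$, call a vertex \emph{busy} if it lies in at least $\sqrt\eta m$ of $T_1,\dots,T_{j-1}$. At most $2\sqrt\eta N$ vertices are busy. A busy vertex will be put into $T_j$ only if it lies in $S_j$. So no vertex will ever lie in more than $\sqrt\eta m+1+\zeta m\le2\sqrt\eta m$ of the sets. Block $i$ uses at most $2q_i$ edges at a vertex of $T_i$ and at most two edges at any other vertex. Hence, at all times,
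\begin{equation}\label{loss}
\text{at most $5\sqrt\eta N$ edges have been used at each vertex.}
\end{equation}

Let $H'$ be the graph of edges unused at the start of block $j$. Form a set $R$ by including each non-busy vertex independently with probability $\eta$. With probability $1-o(1)$ the following hold.
\begin{itemize}
\item[(1)] $|R\cap Z|=\eta|Z|\pm3\eta^{3/2}N$ for each side $Z$.
\item[(2)] Every $v\in V$ has $2k\eta\pm8\eta^{3/2}N$ neighbours in $R$ in the graph $H'$.
\item[(3)] All $x\in X$ and $y\in Y$ are joined in $H'$ by at least $(\beta/2)(\eta N)^{L-1}$ walks of length $L$ whose inner vertices lie in $R$.
\end{itemize}
Indeed, (1) and (2) follow from~\eqref{degrees}, \eqref{loss} and Chernoff's bound. By Proposition~\ref{core}(ii), at least $(3\beta/4)N^{L-1}$ walks of length $L$ from $x$ to $y$ in $H'$ have distinct, non-busy inner vertices. A given vertex is an inner vertex of at most $LN^{L-2}$ of them. So (3) follows from McDiarmid's bounded differences inequality. Fix such a set $R$.

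Since the $f_c$ are balanced, (b) implies that $|X|=|Y|\pm\zeta N$. So by (1) we can obtain a set $T_j$ satisfying (T2) by adding at most $7\eta^{3/2}N$ non-busy vertices to $R\cup S_j$. Then $|T_j\setminus R|\le8\eta^{3/2}N$ and $|T_j|\le2\eta N$.

In $H'$, every vertex has at least $\beta N/2$ neighbours outside $T_j$. By inclusion--exclusion, among any $\lceil4/\beta\rceil$ vertices of $(X\cap R)\setminus S_j$ there are two with at least $\beta^2N/20\ge q_j$ common neighbours outside $T_j$. This gives $x_j,x_j'$ and $W_j$.

While treating block $j$ we will use at most $2q_j\le\eta^2N$ edges at each vertex. So the following holds throughout.
\begin{itemize}
\item[($*$)] If $B\subseteq T_j$ and $|T_j\setminus B|\le\eta^2N$, then the currently unused edges inside $B$ form a $(\beta/4,L)$-core on $B$ whose degrees differ by at most $\eta^{1/3}|B|$.
\end{itemize}
To see this, note that $|B|=(1\pm15\sqrt\eta)\eta N$, and that all degrees in this graph are $2k\eta\pm17\eta^{3/2}N$. Moreover, counting as in Proposition~\ref{core}(ii), each pair of vertices loses at most $2L\eta^2N|R|^{L-2}\le(\beta/8)(\eta N)^{L-1}$ of the walks in (3).

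We now construct the graphs $P_c'$ for $c\in K_j$ one at a time, each starting with no edges. The \emph{demand} of $v\in T_j$ is $f_c(v)$ minus its current degree in $P_c'+\{x_jx_j'\}$. Call $v$ a \emph{terminal} if its demand is $1$, and \emph{fresh} if its demand is $2$. The demand is initially balanced on $H[T_j]$; in the bipartite case this uses (T2). Adding edges of $H[T_j]$ preserves this, and in particular the number of terminals is always even. Until the last step we ensure that $P_c'+\{x_jx_j'\}+M_c$ is a linear forest in which $w_c$ is an isolated terminal. In this forest terminals have degree at most one and fresh vertices are isolated.

Suppose that there are at least four terminals. Each path of the forest contains at most two of them, so there are terminals $u,u'\ne w_c$ on different paths. Apply ($*$) to the set consisting of $u,u'$ and all fresh vertices. By Proposition~\ref{core}(i), there is a $uu'$-path of at most $L+1$ unused edges whose inner vertices are fresh. Add it to $P_c'$. This creates no cycle and reduces the number of terminals by two. At the start at most $\zeta N+2$ vertices of $T_j$ are not fresh, so this number never exceeds $(L+1)(\zeta N+2)<\eta^2N-1$. Thus ($*$) does apply at each step.

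Eventually the only terminals are $w_c$ and one other vertex $u$. If $H$ is bipartite and they lie on the same side, use ($*$) to add an unused edge from $u$ to a fresh vertex, and rename this vertex $u$. Now $w_c$ and $u$ lie on opposite sides. Let $B$ consist of $w_c,u$ and all fresh vertices. Since the demand is balanced, $|B\cap X|=|B\cap Y|$. By ($*$) and Corollary~\ref{hampath}, there is a $w_cu$-path of unused edges with vertex set $B$. Add it to $P_c'$. As $w_c$ was isolated, no cycle is created. All demands are now zero, so (T3) holds.
\end{proof}

\subsection{Distributing the remaining edges}

Fix the objects given by Lemma~\ref{equalise}. Let $H^*$ be obtained from $H$ by deleting the edges of all the graphs in (T4). Define
\[
g_j(v):=\begin{cases}0&\text{if }v\in T_j,\\ 2q_j-2&\text{if }v\in W_j,\\ 2q_j&\text{otherwise.}\end{cases}
\]
Block $j$ has used exactly $\sum_{c\in K_j}f_c(v)-g_j(v)$ edges at $v$. So (a) gives $d_{H^*}=\sum_jg_j$.

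\begin{lemma}\label{split}
$H^*$ has a decomposition into graphs $H_1,\dots,H_m$ such that $d_{H_j}=g_j$ and
\[
e_{H_j}(A,B)\ge\frac\eta m\,e_{H^*}(A,B)-2N^{7/4}\qquad\text{for all }A,B\subseteq V\setminus T_j.
\]
\end{lemma}

\begin{proof}
Independently give each edge of $H^*$ at most one label from $[m]$, each label having probability $\eta/m$. Let $G_j$ consist of the edges with label $j$ that avoid $T_j$. By the Chernoff--Hoeffding bound and a union bound, we may assume that $\Delta(G_j)\le2\eta N/m$ and $e_{G_j}(A,B)\ge(\eta/m)e_{H^*}(A,B)-N^{7/4}$ for all $j$ and all $A,B\subseteq V\setminus T_j$.

Take disjoint sets $\Sigma_j$ of size $2q_j$, and let $\Sigma$ be their union. By~\eqref{degrees} and Vizing's theorem, $G_j$ decomposes into matchings $I_\sigma$ with $\sigma\in\Sigma_j$. By exchanging edges along alternating paths we may assume that their sizes differ by at most one. Then each has size at most $2\eta N/\beta$. Assign a vertex $y_\sigma\in W_j$ to each $\sigma\in\Sigma_j$, using each vertex of $W_j$ twice. If $I_\sigma$ has an edge at $y_\sigma$, remove this edge from $I_\sigma$ and from $G_j$. This removes at most $2q_j$ edges from $G_j$.

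For $\sigma\in\Sigma_j$ put $V_\sigma:=V\setminus(T_j\cup V(I_\sigma)\cup\{y_\sigma\})$. This set has size at least $(1-\sqrt\eta)N$, and its indicator function is balanced by (T2). Each vertex $v$ lies in $V_\sigma$ for exactly $g_j(v)-d_{G_j}(v)$ elements $\sigma\in\Sigma_j$.

Let $H^{**}$ be obtained from $H^*$ by deleting the edges of all the $G_j$. Then $v$ lies in exactly $d_{H^{**}}(v)$ of the sets $V_\sigma$. By~\eqref{degrees}, \eqref{loss} and Proposition~\ref{core}(ii), $H^{**}$ is a $(\beta/2,L)$-core of minimum degree at least $|\Sigma|-6\sqrt\eta N$. So Theorem~\ref{palette} decomposes $H^{**}$ into matchings with vertex sets $V_\sigma$. Let $H_j$ be the union of $G_j$ and the matchings indexed by $\Sigma_j$.
\end{proof}

\subsection{Proof of Lemma~\ref{complete}}

Fix $j$, and view $H_j$ as a graph on $V\setminus T_j$. All its degrees are even. Take a maximal family of edge-disjoint $4$-cycles in $H_j$, and orient each of them cyclically in one of the two directions, independently at random. The remaining graph has no $4$-cycle, so it has $O(N^{3/2})$ edges. Its degrees are even, so we can orient it with equal in- and outdegree at every vertex. By Hoeffding's inequality and a union bound, some outcome is an orientation of $H_j$ with at least $e_{H_j}(A,B)/2-N^{7/4}$ arcs from $A$ to $B$, for all $A,B\subseteq V\setminus T_j$.

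Add a new vertex $z_j$ to the side $X\setminus T_j$, and join it to every vertex of $W_j$ by two opposite arcs. The resulting digraph $R_j$ is $q_j$-regular. It is plain if $H$ is plain. Otherwise it is bipartite, and its sides have equal size by (T2).

By~\eqref{loss} and Proposition~\ref{core}(ii), $H^*-T_j$ is a $(\beta/2,L)$-core. Let $X',Y'$ be the sides of $R_j$, in either order. Then Proposition~\ref{core}(iii) and Lemma~\ref{split} imply that, for all $S\subseteq X'$ and $T\subseteq Y'$,
\[
e_{R_j}(S,Y'\setminus T)+e_{R_j}(X'\setminus S,T)\ge\frac{\eta\beta}{4Lm}|S||Y'\setminus T|-5N^{7/4}.
\]
Let $\tau$ be given by Theorem~\ref{hamdec} with $\beta/(3m)$ in place of $\beta$. Since $1/N\ll1/m$, Proposition~\ref{cuts} shows that $R_j$ is a robust $(\nu,\tau)$-outexpander for some $\nu>0$ independent of $N$. So by~\eqref{degrees} and Theorem~\ref{hamdec}, $R_j$ decomposes into $q_j$ directed Hamilton cycles.

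In each cycle, replace the arc $z_jy$ leaving $z_j$ by the edge $x_jy$, and the arc $y'z_j$ entering $z_j$ by the edge $y'x_j'$. Ignoring directions, we obtain a decomposition of $H_j\cup H[\{x_j,x_j'\},W_j]$ into $q_j$ paths from $x_j$ to $x_j'$. The set of inner vertices of each path is $V\setminus T_j$. Assign these paths bijectively to the colours $c\in K_j$, and let $P_c$ be the union of $P_c'$ and its path.

Once this is done for every $j$, the graphs $P_c$ decompose $H$. By (T3) and (b), $d_{P_c}=f_c$. Finally, $P_c+M_c$ is obtained from the forest in (T3) by subdividing the added edge $x_jx_j'$. So it is a forest. \qed

\section{The proof of Theorem~\ref{main}}\label{final}

We first pass to a regular graph, using a standard embedding which goes back to Erd\H os and Kelly~\cite{EK}. Let $G$ have $n$ vertices and maximum degree $\Delta$. Put $k:=\lceil(\Delta+1)/2\rceil$ and $D:=2k-1$, so that $\Delta\le D\le n$. Take a graph $G'$ on $n$ new vertices with $e(G)$ edges whose degrees differ by at most one, and list its vertices in order of increasing degree. Running through this list cyclically, join each $v\in V(G)$ in turn to the next $D-d_G(v)$ vertices. This adds $Dn-2e(G')$ edges, spread as evenly as possible over $V(G')$, with the earlier vertices receiving the larger share. The result is a $D$-regular graph on $2n$ vertices which contains $G$.

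Linear arboricity does not increase on passing to a subgraph. So, after halving $\alpha$, we may assume that $G$ itself is $D$-regular with $D=2k-1\ge\alpha n$.

Put $\tau:=\alpha^2/8$. For each $\nu$, define $\beta,L$ by~\eqref{betaL}, and then choose $p,\gamma,\eps$ as required by~\eqref{hier} and Lemma~\ref{getcores}. These constants depend only on $\nu$ and $\alpha$. So there is a non-decreasing function $g$ such that all these requirements are met whenever $\rho\le g(\nu)$ and $1/n\le g(\rho)$. Apply Theorem~\ref{structure} with this function. Then Lemma~\ref{getcores} gives the set $U$ and the cores, and Lemma~\ref{skeleton} gives $Q_c$, $f_c$ and $S_j$.

We process the cores one at a time, adding their edges to the linear forests $Q_c$. Let $H$ be the next core, and let $N\ge\alpha n/2$ be its order. No edge at a vertex of $H$ has been added so far. For each $c$, let $M_c$ consist of those pairs of distinct vertices in $V(H)\cap f_c^{-1}(1)$ which are the two ends of a component of the current forest $Q_c$. These pairs are disjoint, and none contains the vertex given by (Q4). By (Q1)--(Q3), the remaining hypotheses of Lemma~\ref{complete} hold with $\zeta:=8/(\alpha p)$ and the sets $S_j\cap V(H)$. Let $P_1,\dots,P_k$ be the resulting decomposition of $H$.

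By (Q2), $Q_c\cup P_c$ has maximum degree at most two. Suppose that it contains a cycle. This cycle uses an edge of $P_c$. Consider any maximal non-trivial segment of the cycle lying in $Q_c$. Its ends are incident with edges of both $Q_c$ and $P_c$, so by (Q2) each has degree one in $Q_c$ and satisfies $f_c=1$. Hence they form a pair of $M_c$. Replacing every such segment by its pair gives a cycle in $P_c+M_c$, a contradiction. So $Q_c\cup P_c$ is a linear forest, and we take it as the new $Q_c$.

When all the cores have been processed, $Q_1,\dots,Q_k$ form a decomposition of $G$ into $k=\lceil(\Delta+1)/2\rceil$ linear forests. \qed

\end{document}
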